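\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{A martingale proof of the return times theorem beyond duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Demeter, Lacey, Tao and Thiele on return
times averages and signed series for $f\in L^p$, $p>1$, and $g\in L^q$, $q\ge2$.
Dyadic martingales take the place of wave packets and trees. One variational
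inequality gives both the maximal estimates and the convergence.
\end{abstract}

\maketitle

\section{Introduction}

A pointwise ergodic theorem usually rests on two facts, a maximal inequality and
convergence on a dense class. A variational inequality supplies both, and for
martingales such an inequality is classical. In this paper we show that the return
times theorem outside the duality range is a short distance from the martingale case.

By a dynamical system $(X,\Sigma,\mu,\tau)$ we mean a probability space with an
invertible, bimeasurable, measure preserving map. The subject starts with the
following result.

\begin{theorem}[Bourgain, see the appendix to \cite{Bo}]\label{t:bourgain}
Let $f\in L^\infty(X)$. For almost every $x$ the following is true: whenever
$(Y,\mathcal F,\nu,\sigma)$ is a dynamical system and $g\in L^\infty(Y)$, the averages
$\frac1N\sum_{n=0}^{N}f(\tau^nx)g(\sigma^ny)$ converge for almost every $y$.
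\end{theorem}

H\"older's inequality extends this to $f\in L^p$ and $g\in L^q$ with $1/p+1/q\le1$,
while the statement is false for $p=q=1$ \cite{ABM}. Demeter, Lacey, Tao and Thiele
\cite{DLTT} proved it for all $p>1$ and $q\ge2$. They also treated the series with
weights $1/n$, where the maximal inequality contains the Carleson--Hunt theorem. Their
proof expands $f$ into wave packets, sorts these into trees by a Bessel inequality,
and establishes maximal, oscillation and square function estimates for the model sums.

For the averages, Demeter \cite{De} simplified the model sums and reached some
exponents $q<2$; see also \cite{NOT}. That argument is again one of time-frequency
analysis. We do not consider $q<2$ here. Oberlin \cite{Ob} obtained variational bounds
in the Walsh model, and Krause \cite{Kr} gave an analytic treatment of bounded
functions. Recently Fragkos and Krause \cite{FK1,FK2} found a real-variable proof of
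Carleson's theorem and of variational Wiener--Wintner estimates. These correspond to
the case in which $g$ is a character.

We prove the convergence theorems and maximal inequalities of \cite{DLTT} in their full
range. Apart from textbook real analysis, the only results we quote are the martingale
inequalities of Burkholder and L\'epingle. In particular we assume neither
Theorem~\ref{t:bourgain}, nor Carleson's theorem, nor Bourgain's multi-frequency lemma.

\section{Notation and terminology}

Put $e_\theta(y)=e^{2\pi i\theta y}$, $\widehat g(\theta)=\int ge_{-\theta}$ and
$K_t(y)=t^{-1}K(y/t)$. The Fourier multiplier with symbol $m$ is written $m(D)$.
The dyadic intervals of \emph{generation} $k$ are those of length $2^{-k}$. The one
containing $x$ is $I_k(x)$, and $E_kF(x)$ is the mean of $F$ over $I_k(x)$. We let
$h=1_{[0,1/2)}-1_{[1/2,1)}$, and $h_I$ is the function equal to $1$ on the left half of
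$I$, to $-1$ on the right half, and to $0$ elsewhere. Constants implied by $\lesssim$
may depend on the exponents and on the kernel $K$, but never on the number of scales.

The $r$-variation of a family $(c_t)$ in a normed space is
\[
V^r(c_t)=\sup_{t_0<\dots<t_J}\Big(\sum_{j=1}^J\|c_{t_j}-c_{t_{j-1}}\|^r\Big)^{1/r}.
\]
For functions $F_t$, the symbol $V^r(F_t)$ is the pointwise variation and
$V^r(F_t;L^2)$ is the variation in $L^2$. A \emph{block} is a finite set of consecutive
integers. For a finite sequence $(a_k)$, the variation of the partial sums is
\[
S^r(a_k)=\sup\Big(\sum_B\Big|\sum_{k\in B}a_k\Big|^r\Big)^{1/r},
\]
where the supremum is over families of disjoint blocks. Note that
$S^r(a_k)\le\sum|a_k|$, and that $V^r(c_k)\le2(\sum|c_k|^2)^{1/2}$ when $r\ge2$.

\begin{theorem}[Burkholder \cite{Bu}, L\'epingle \cite{Le}]\label{t:mart}
Let $r>2$ and $1<s<\infty$. Every finite sequence $(\Delta_k)$ of complex martingale
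differences satisfies
\[
\|S^r(\Delta_k)\|_s\lesssim\Big\|\Big(\sum_k|\Delta_k|^2\Big)^{1/2}\Big\|_s
\lesssim\Big\|\sum_k\Delta_k\Big\|_s,
\]
with constants depending only on $r$ and $s$.
\end{theorem}

For a nonnegative function $\Phi$ of $(x,z)\in\R^2$ that depends on $g\in L^2(\R)$, we
abbreviate
\[
\|\Phi\|_{p,*}=\Big\|\sup_{\|g\|_2=1}\|\Phi\|_{L^2_z(\R)}\Big\|_{L^p_x(\R)}.
\]
In all our uses the inner norm is lower semicontinuous in $g$. The supremum may
therefore be taken over a countable set, and it is measurable.

\section{Main results and overview of the proof}

The first two statements are Theorem 3.1 with Corollary 3.11, and Theorems 3.2 and 3.4,
of \cite{DLTT}.

\begin{theorem}\label{t:conv}
Let $1<p\le\infty$, $2\le q\le\infty$ and $f\in L^p(X)$. There is a set $X_0\subseteq X$
of full measure such that for all $x\in X_0$, all systems $(Y,\mathcal F,\nu,\sigma)$ and
all $g\in L^q(Y)$, both
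\begin{equation}\label{e:two}
\frac1N\sum_{n=0}^Nf(\tau^nx)g(\sigma^ny)
\qquad\text{and}\qquad
\sum_{0<|n|\le N}\frac{f(\tau^nx)g(\sigma^ny)}n
\end{equation}
converge for almost every $y$ as $N\to\infty$.
\end{theorem}

\begin{theorem}\label{t:max}
Let $1<p<\infty$ and $f\in L^p(X)$. There is a measurable function $Rf$ with
$\|Rf\|_p\lesssim\|f\|_p$ such that, for all $x$, $Y$ and $g\in L^2(Y)$, the supremum over
$N$ of the modulus of either expression in \eqref{e:two} has $L^2_y(Y)$ norm at most
$Rf(x)\|g\|_2$.
\end{theorem}

For the averages this also holds with $p=\infty$, directly from the maximal ergodic
theorem. Both results come from an estimate on the line. For $K,g\in L^2(\R)$ and $f$
bounded with bounded support, set
\[
A^K_t(f,g)(x,z)=\int f(x+y)g(z+y)K_t(y)\,dy.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:triv}
|A_t^K(f,g)|\le t^{-1/2}\|f\|_\infty\|g\|_2\|K\|_2 .
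\end{equation}

\begin{theorem}\label{t:real}
Let $K\in L^2(\R)$ have a Fourier transform that is smooth away from the origin, with
\begin{equation}\label{e:K}
|\widehat K^{(n)}(\xi)|\lesssim_n|\xi|^{-n}\min(|\xi|,|\xi|^{-1}),\qquad n\ge1.
\end{equation}
Then for $1<p<\infty$ and $2<\rho<\infty$,
\[
\Big\|\sup_{t>0}|A^K_t(f,g)|\Big\|_{p,*}
\le\big\|V^\rho\big(A_t^K(f,g):t>0\big)\big\|_{p,*}\lesssim\|f\|_p .
\]
\end{theorem}

The first inequality holds because $A^K_t\to0$ as $t\to\infty$. Restricting to $t=2^k$
gives the main analytic result of \cite{DLTT}, Theorem 3.5 there. By H\"older's
inequality we also recover the oscillation estimate \cite[Theorem 3.14]{DLTT} over $J$
ranges of scales, with the bound $J^{1/2-1/\rho}$.

Section~\ref{s:transfer} derives the ergodic statements. The proof of
Theorem~\ref{t:real} then runs as follows. Averaging over dyadic grids replaces $K$ by
a Haar function (Section~\ref{s:disc}). For fixed $x$ we obtain Fourier multipliers
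acting on $g$. At a fixed frequency $\theta$, their symbols are modelled on the
increments of the martingale $E_k(fe_\theta)$. A greedy algorithm lists the frequencies
near which this martingale can exceed a multiple of $\delta=2^{-n}$
(Section~\ref{s:select}). At most points $x$ there are only $\delta^{-O(1)}$ of them.

We stop the martingale when $\theta$ comes near a listed frequency, and subtract the
results for $\delta$ and $\delta/2$. The difference lives near few frequencies. It is
also dominated by a martingale bounded by $O(\delta)$, so its variation at each listed
frequency is at most $\delta^{1/2}$ outside a very small set (Section~\ref{s:var}).
The multi-frequency estimate of Section~\ref{s:multi} costs $\delta^{-1/4}$, and we sum
over $\delta$ in Section~\ref{s:proof}. Since everything is exactly localized in $x$,
there are no tails to estimate. All $p$ are treated by the same argument.

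Several ideas are borrowed. The plan of estimating pointwise outside an exceptional
set, using a weighted form of Bourgain's lemma \cite{Bo}, is that of \cite{DLTT}.
Variational forms of that lemma appear in \cite{NOT,Ob,DOP}, and Lemma~\ref{l:bourgain}
follows Bourgain's method. Averaging Haar shifts is due to Petermichl \cite{Pe}, and
was extended to other kernels by Vagharshakyan \cite{Va}. The greedy algorithm is the
usual energy decrement; Alves and Grafakos \cite[\S4.1]{AG} run it down a grid in the
same way. The closest precedent for Sections~\ref{s:var} and~\ref{s:proof} is
\cite{FK1}. There too $f$ is truncated at height about $\delta^{-1/(p-1)}$, scales are
sorted by the size of local Fourier coefficients, and each frequency is compared with
a selected one at logarithmic cost. What we add is the reduction to exact martingales,
the cutoffs \eqref{e:cut}, which are at once predictable in $x$ and Lipschitz in
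$\theta$, and the short route to Proposition~\ref{p:multi} that this regularity allows.

\section{Transfer to dynamical systems}\label{s:transfer}

In this section we assume Theorem~\ref{t:real}.

\subsection{The transferred inequality}
Let $K$ be smooth and equal to $c/y$ for large $|y|$, where $c=0$ is allowed. Then
$\kappa=(yK)'$ is smooth, compactly supported and of mean zero. Away from the origin
$\widehat K'$ agrees with the Schwartz function $-\widehat\kappa(\xi)/\xi$, so
\eqref{e:K} holds. Moreover $K-K_t=\int_1^t\kappa_s\,ds/s$. For a sequence
$u=(u_n)_{n\in\Z}$ and an integer $T\ge1$ define
\[
[u]_T=\max_{1\le N\le T}\frac1N\sum_{|n|\le N}|u_n|
+V^3\Big(\sum_nu_n(K-K_t)(n):1\le t\le T\Big).
\]
This seminorm involves only the $u_n$ with $|n|\le T'$, for some integer $T'$. Write
$[u]=\sup_T[u]_T$ and $u^*=\sup_{N\ge1}\frac1N\sum_{|n|\le N}|u_n|$.

\begin{proposition}\label{p:transfer}
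For $1<p<\infty$ and $f\in L^p(X)$ there is a measurable function $R_Kf$ with
$\|R_Kf\|_p\lesssim\|f\|_p$ such that for all $x$, $Y$ and $g\in L^2(Y)$,
\[
\big\|\,[(f(\tau^nx)g(\sigma^ny))_n]\,\big\|_{L^2_y(Y)}\le R_Kf(x)\|g\|_2 .
\]
\end{proposition}

\begin{proof}
We use Calder\'on's method \cite{Ca}. For a sequence $\phi$ let
\[
R_T(\phi)=\sup_{\|\psi\|_{\ell^2}=1}
\big\|\,[(\phi(n)\psi(b+n))_n]_T\big\|_{\ell^2_b}.
\]
This is a seminorm in finitely many coordinates of $\phi$, hence continuous. We claim
that for finitely supported $\phi$,
\begin{equation}\label{e:Z}
\sum_{a\in\Z}R_T(\phi(a+\cdot))^p\lesssim\sum_{n\in\Z}|\phi(n)|^p .
\end{equation}
Put $F=\sum\phi(n)1_{[n,n+1)}$, $G=\sum\psi(n)1_{[n+1/4,n+1/2)}$ and
$u_n=\phi(a+n)\psi(b+n)$. If $x-a$ and $z-b$ lie in $[0,1/4)$, then
$F(x+y)G(z+y)=\sum u_n1_{J_n}(y)$, where $J_n\subset(n,n+\frac12)$ is an interval of
length $1/4$. For a fixed smooth bump $P\ge1_{[-2,2]}$ and all $s\ge1$, it follows that
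\[
u^*\le4\sup_tA^P_t(|F|,|G|)(x,z),\qquad
\Big|\sum_nu_n\kappa_s(n)-4A_s^\kappa(F,G)(x,z)\Big|\lesssim\frac{u^*}s .
\]
Integrating the second bound against $ds/s$ gives
\[
[u]\lesssim V^3\big(A^K_t(F,G)(x,z)\big)+\sup_tA_t^P(|F|,|G|)(x,z).
\]
So \eqref{e:Z} follows from Theorem~\ref{t:real}.

Apply \eqref{e:Z} to $\phi(n)=f(\tau^nx)1_{|n|\le M+T'}$ and keep the terms $|a|\le M$.
Integrate in $x$, divide by $2M+1$ and let $M\to\infty$. This shows that
$R_T((f(\tau^nx))_n)$ has $L^p(X)$ norm $\lesssim\|f\|_p$. Let $R_Kf(x)$ be its
increasing limit as $T\to\infty$. For fixed $x$, insert
$\psi(n)=g(\sigma^ny)1_{|n|\le M+T'}$ in the definition of $R_T$ and keep the terms
$|b|\le M$. Square, integrate in $y$ and divide by $2M+1$. Letting $M\to\infty$ and then
$T\to\infty$ finishes the proof.
\end{proof}

Below, $u_n=f(\tau^nx)g(\sigma^ny)$. As the measures are finite, we may assume that
$p<\infty$ and $q=2$.

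\subsection{Theorems~\ref{t:conv} and~\ref{t:max} for the averages}
The maximal inequality is contained in Proposition~\ref{p:transfer}. For convergence we
may take $f,g\ge0$. For each $\epsilon=1/j$, $j\ge2$, choose a smooth $K$ with
$1_{[\epsilon,1]}\le K\le1_{[0,1+\epsilon]}$. Let $x$ be such that $R_Kf(x)<\infty$ for
all these kernels. Then for almost every $y$ we have $u^*<\infty$, and the limits
$\ell_\epsilon=\lim_{t\to\infty}\sum u_nK_t(n)$ exist, since the variations are finite.
Taking $t=N$ and $t=N/(1+\epsilon)$ shows that
\[
\limsup_N\frac1N\sum_{n=0}^Nu_n-\epsilon u^*\le\ell_\epsilon
\le(1+\epsilon)\liminf_N\frac1N\sum_{n=0}^Nu_n .
\]
Now let $\epsilon\to0$.

\subsection{Theorems~\ref{t:conv} and~\ref{t:max} for the series}
Take $K$ smooth, odd and equal to $1/y$ for $|y|\ge1$. Then
\[
\sum_{0<|n|\le N}\frac{u_n}n
=\sum_nu_n(K-K_N)(n)+\frac1N\sum_{n=1}^N(u_n-u_{-n})K(n/N).
\]
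Both terms are $O([u])$, which gives the maximal inequality. The first term converges
when $[u]<\infty$. Apply the result for averages to $(\tau,\sigma)$ and to
$(\tau^{-1},\sigma^{-1})$. For $x$ in a set of full measure depending only on $f$, and
almost every $y$, the Ces\`aro means of $u_n-u_{-n}$ have a limit $\ell$. Summation by
parts then shows that the second term tends to $\ell\int_0^1K$.

\section{Discretization}\label{s:disc}

From now on $p$ and $\rho$ are as in Theorem~\ref{t:real}. For a bounded $1$-periodic
function $w$ and $k\ge0$, define
\[
Q_k(f,g)(x,z)=w(2^kx)\,2^k\int f(x+y)g(z+y)h_{I_k(x)}(x+y)\,dy .
\]

\begin{theorem}\label{t:model}
Suppose that $|w|\le1$, and that $E_{m+1}w=w$ and $E_mw=0$ for some $m\ge0$. Then for
$f\in L^p(\R)$,
\[
\big\|S^\rho\big(Q_k(f,g):0\le k<N\big)\big\|_{p,*}\lesssim\|f\|_p,
\]
uniformly in $w$, $m$ and $N$.
\end{theorem}

\begin{proof}[Proof that Theorem~\ref{t:model} implies Theorem~\ref{t:real}]
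For $\kappa\in L^2$ let $\|\kappa\|_\cA\in[0,\infty]$ be the best constant in
\[
\big\|S^\rho\big(A^\kappa_{2^{-k}}(f,g):0\le k<N\big)\big\|_{p,*}
\le\|\kappa\|_\cA\|f\|_p ,
\]
over all $N$ and all bounded $f$ with bounded support. Rescaling $x$ and $z$ shows that
$\|\kappa_s\|_\cA=\|\kappa\|_\cA$ for $s>0$. By \eqref{e:triv} and Minkowski's inequality,
$\|\cdot\|_\cA$ is subadditive for series and integrals that converge in $L^2$.

\emph{Step 1: averaging over translations.}
Let $w$ be $1$-periodic, Lipschitz on $[0,1)$ and of mean zero. Then
$w=\sum_{m\ge0}(E_{m+1}-E_m)w$, and the $m$th term is bounded by $2^{-m}\Lip(w)$. So the
conclusion of Theorem~\ref{t:model} holds for $w$, with a factor $\Lip(w)$. We have
$h_{I_k(x)}(x+y)=h(\{2^kx\}+2^ky)$, where braces denote the fractional part. Hence
\[
\int_0^1Q_k(f(\cdot-v),g)(x+v,z)\,dv=A^\gamma_{2^{-k}}(f,g)(x,z),
\qquad\gamma(y)=\int_0^1w(v)h(v+y)\,dv,
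\]
and so $\|\gamma\|_\cA\lesssim\Lip(w)$. Let $\eta^s=1_{[-s,0)}-1_{[0,s)}$ with $1\le s\le2$.
If $b$ is Lipschitz, supported in $[-1,1]$ and of mean zero, the choice $w(v)=b(s-2sv)$
on $[0,1)$ gives $\eta^s*b=4s^2\gamma_{2s}$. Therefore
\begin{equation}\label{e:eta}
\|\eta^s*b\|_\cA\lesssim\Lip(b).
\end{equation}

\emph{Step 2: averaging over dilations.}
Let $\zeta$ be smooth and supported in $[-1,1]$. The function
\[
Z(y,s)=\eta^s*\zeta'(y)=\zeta(y+s)-2\zeta(y)+\zeta(y-s)
\]
satisfies $(\partial_s^2-\partial_y^2)Z=2\zeta''(y)$. Fix $\psi\in C_c^\infty(1,2)$ with
integral $1$. Multiplying by $\psi(s)$ and integrating by parts, we get
\[
2\zeta''=\int_1^2\eta^s*\big(\psi''(s)\zeta'-\psi(s)\zeta'''\big)\,ds .
\]
By \eqref{e:eta}, $\|\zeta''\|_\cA\lesssim\|\zeta\|_{C^4}$. For a Schwartz function $\zeta$
we deduce that
\begin{equation}\label{e:schwartz}
\|\zeta''\|_\cA\lesssim\max_{0\le n\le4}\sup_y(1+|y|)^4|\zeta^{(n)}(y)| .
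\end{equation}
Indeed, a smooth dyadic partition of unity gives $\zeta(y)=\sum_{l\ge0}\zeta^l(2^{-l}y)$,
where the $\zeta^l$ are supported in $[-1,1]$ and their $C^4$ norms are controlled by the
right side of \eqref{e:schwartz}. Then $\zeta''=\sum_l2^{-l}((\zeta^l)'')_{2^l}$.

\emph{Step 3: the kernel $K$.}
Define $\kappa\in L^2$ by $\widehat\kappa(\xi)=-\xi\widehat K'(\xi)$. This function
satisfies the bounds \eqref{e:K} for all $n\ge0$. A Littlewood--Paley decomposition
therefore gives $\kappa=\sum_{j\in\Z}2^{-|j|}((\zeta^j)'')_{2^j}$, where now the
$\widehat{\zeta^j}$ are supported in $\frac12\le|\xi|\le2$ and have derivatives of each
order bounded uniformly in $j$. By \eqref{e:schwartz}, $\|\kappa\|_\cA\lesssim1$.
Taking Fourier transforms, we see that for $t<t'$,
\[
K_t-K_{t'}=\int_t^{t'}\kappa_s\frac{ds}s
=\int_1^2\sum_{k:\,t\le s2^k<t'}\kappa_{s2^k}\frac{ds}s .
\]
Disjoint intervals $[t,t')$ give disjoint blocks of $k$. Thus
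\[
V^\rho\big(A^K_t:2^{-N}\le t\le2^N\big)
\le\int_1^2S^\rho\big(A^\kappa_{s2^k}:-N\le k<N\big)\frac{ds}s .
\]
Take norms and let $N\to\infty$.
\end{proof}

The remaining sections prove Theorem~\ref{t:model}. The integer $N$ is fixed throughout.

\section{Selection of frequencies}\label{s:select}

A \emph{list} is a finite family $\cP$ of pairs $(I,\xi)$, with repetitions allowed,
where $\xi\in\R$ and $I$ is a dyadic interval of one of the generations $0,\dots,N-1$.
We measure how close $\theta$ is to the list by
\[
U_k(x,\theta)=\sum_{(I,\xi)\in\cP,\ I\supseteq I_k(x)}\frac{2^k}{|\theta-\xi|}
\in[0,\infty].
\]

\begin{lemma}\label{l:select}
For $F\in L^2(\R)$ and $\delta>0$ there is a list $\cP$ with
$\sum_{(I,\xi)\in\cP}|I|\le2\delta^{-2}\|F\|_2^2$ such that
\[
|E_{k+1}(Fe_\theta)(x)|\le\delta\big(1+U_k(x,\theta)\big)
\qquad\text{for all $x$, $\theta$ and $0\le k<N$.}
\]
\end{lemma}

\begin{proof}
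Start with $G=F$, and go through the stages $k=0,\dots,N-1$ in order. At stage $k$,
suppose that $|\int_JGe_\xi|>\delta|J|$ for some $\xi$ and some $J$ of generation $k+1$.
Let $c$ have modulus $\delta$ and the same argument as this integral. Replace $G$ by
$G-c1_Je_{-\xi}$, and put $(I,\xi)$ on the list, where $I$ is the parent of $J$. Repeat
until no such $J$ and $\xi$ remain.

Each step lowers $\|G\|_2^2$ by more than $\delta^2|J|\ge\delta^22^{-N}$. So the process
ends, and the bound on $\sum|I|$ holds. At the end of stage $k$ we have
$|E_{k+1}(Ge_\theta)|\le\delta$ for all $\theta$. At that moment, on $I_{k+1}(x)$, the
function $F-G$ is a sum of terms $ce_{-\xi}$ that come from distinct entries $(I,\xi)$
with $I\supseteq I_k(x)$. It remains to note that
$|E_{k+1}e_{\theta-\xi}|\le2^{k+1}/(\pi|\theta-\xi|)$.
\end{proof}

\section{A weighted multi-frequency lemma}\label{s:multi}

In this section $2<r\le(2+\rho)/2$. The letter $C$ in an exponent denotes a constant
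that depends only on $\rho$. For a partition $\cB$ of the index set of a finite sequence
into blocks, write
\[
V^\rho_\cB(c_k)=\Big(\sum_{B\in\cB}V^\rho(c_k:k\in B)^\rho\Big)^{1/\rho}.
\]
Refining $\cB$ does not increase this quantity. The following facts are standard;
the last is the Rademacher--Menshov inequality in the form of \cite{LL}.

\begin{lemma}\label{l:elem}
Let $(c_k)$ be a finite sequence in a normed space.
\begin{enumerate}
\item[(a)] $V^\rho(c_k)\lesssim V^2(c_{\min B}:B\in\cB)+V^\rho_\cB(c_k)$ for every $\cB$.
\item[(b)] For $L\ge1$ there is a partition $\cB$ into at most $2L^C$ blocks with
$V^\rho_\cB(c_k)\le2L^{-1/2}V^r(c_k)$.
\item[(c)] Any functions $F_0,\dots,F_{J-1}$ in an $L^2$ space satisfy
$\|V^2(F_j)\|_2\lesssim J^{r-2}\,V^r(F_j;L^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $k\in B$ write $c_k=c_{\min B}+(c_k-c_{\min B})$. The second term has norm at most
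$V^\rho(c_k:k\in B)$, and an increasing chain of indices enters and leaves each block
at most once.

(b) Normalize $V^r(c_k)=1$ and put $\eta=L^{-\rho/(\rho-2)}$. Open a new block as soon as
$c_k$ is at distance more than $\eta$ from the first term of the current block. This gives
at most $1+\eta^{-r}$ blocks, and on each the sequence has diameter at most $2\eta$.
Hence $V^\rho_\cB(c_k)^\rho\le(2\eta)^{\rho-r}\le2^\rho L^{-\rho/2}$.

(c) An interval with integer endpoints is a disjoint union of dyadic intervals of length
at least $1$, with at most two of each length. Therefore
\[
V^2(F_j)\le2\sum_{1\le2^l<J}\Big(\sum_i|F_{(i+1)2^l}-F_{i2^l}|^2\Big)^{1/2}.
\]
By H\"older's inequality, each of the $O(\log2J)$ square functions has norm at most
$J^{1/2-1/r}V^r(F_j;L^2)$. Finally $\frac12-\frac1r<r-2$.
\end{proof}

Let $\Lambda\subset\R$ be a nonempty set of at most $L$ points. Put
$d(\theta)=\dist(\theta,\Lambda)$, and let $\Pi_k$ be the multiplier with symbol
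$1_{\{d\le2^k\}}$. The \emph{cells} of a finite set are obtained by assigning each
$\theta\in\R$ to its nearest point in the set, with ties going to the left.

\begin{lemma}\label{l:bourgain}
Let $B=\{u,\dots,v\}$ be a block such that no distance between points of $\Lambda$ lies
in $(2^u,2^v]$. Then $\|V^\rho(\Pi_kg:k\in B)\|_2\lesssim L^{C(r-2)}\|g\|_2$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be a maximal subset of $\Lambda$ with mutual distances greater than $2^v$,
and put $d'=\dist(\cdot,\Lambda')$. By hypothesis $d\le d'\le d+2^u$. Write
$g=\sum_{\xi\in\Lambda'}e_\xi g_\xi$, where $e_\xi g_\xi$ has its Fourier transform in the
$\Lambda'$-cell of $\xi$. With $\varphi(\theta)=(\sin(\pi\theta)/\pi\theta)^2$ we have
\[
\big|1_{\{d\le2^k\}}-\varphi(2^{-k}d')\big|\lesssim\min(2^{-k}d',2^k/d'),\qquad k\in B.
\]
The squares of these errors have bounded sum. By Plancherel's theorem we may therefore
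replace $\Pi_kg$ by $\sum_\xi e_\xi\,\varphi(2^{-k}D)g_\xi$. The operator $\varphi(2^{-k}D)$
is convolution with $2^k(1-2^k|y|)_+$. It is thus the average of $E_k$ over the
translates of the dyadic grid by $t\in[0,2^{-u}]$. So it suffices to estimate
$F_k=\sum_\xi e_\xi E_kg_\xi$, where $E_k$ refers to any one of these grids.

Fix a grid interval $I$ of length $2^{-v}$. Every $c\in\ell^2(\Lambda')$ satisfies
\begin{equation}\label{e:sieve}
\Big|\sum_\xi c(\xi)e_\xi\Big|\le L^{1/2}\|c\|,\qquad
\frac1{|I|}\int_I\Big|\sum_\xi c(\xi)e_\xi\Big|^2\lesssim\|c\|^2 .
\end{equation}
For the second bound, majorize $1_I(z)$ by $3\varphi(2^v(z-z_I))$, where $z_I$ is the
center of $I$. The $e_\xi$ are orthogonal with respect to this weight.

The vectors $c_k=(E_kg_\xi)_{\xi\in\Lambda'}$, $k\in B$, are constant on $I$. Take for them
the partition of Lemma~\ref{l:elem}(b), and apply part (a) to $F_k$. The first term is
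handled by part (c) and the second bound in \eqref{e:sieve}. The second term is handled by
the first bound in \eqref{e:sieve}. We obtain
\[
\int_IV^\rho(F_k)^2\lesssim L^{C(r-2)}|I|\,V^r(c_k)^2
\le L^{C(r-2)}\int_I\sum_\xi V^r(E_kg_\xi)^2,
\]
the last step by Minkowski's inequality. Sum over $I$, apply Theorem~\ref{t:mart} with
$s=2$, and use $\sum_\xi\|g_\xi\|_2^2=\|g\|_2^2$.
\end{proof}

\begin{proposition}\label{p:multi}
Let $L\ge2$, and let $a_0,\dots,a_{N-1}:\R\to\C$ satisfy
\[
a_k=0\ \text{ on }\{d>2^k\},\qquad\Lip(a_k)\le L2^{-k},\qquad
\sup_\theta S^r(a_k(\theta))\le1 .
\]
Then $\|S^\rho(a_k(D)g)\|_2\lesssim L^{C(r-2)}\|g\|_2$.
\end{proposition}

\begin{proof}
Put $m_k=\sum_{j<k}a_j$ for $0\le k\le N$. We must bound $V^\rho(m_k(D)g)$. For each
$\xi\in\Lambda$ apply Lemma~\ref{l:elem}(b) to $(m_k(\xi))_k$, and take the common
refinement of these partitions. Cut also between $k$ and $k+1$ whenever some distance
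between points of $\Lambda$ lies in $(2^k,2^{k+1}]$. The resulting partition $\cB$ has
$J\le L^C$ blocks, each of which satisfies the hypothesis of Lemma~\ref{l:bourgain}, and
\begin{equation}\label{e:flat}
V^\rho_\cB(m_k(\xi))\le2L^{-1/2},\qquad\xi\in\Lambda .
\end{equation}
By Plancherel's theorem and Minkowski's inequality, $V^r(m_k(D)g;L^2)\le\|g\|_2$. In view
of parts (a) and (c) of Lemma~\ref{l:elem}, it remains to bound $V^\rho_\cB(m_k(D)g)$.

Write $g=\sum_{\xi\in\Lambda}g^\xi$ by restricting $\widehat g$ to the cells of $\Lambda$.
Let $k\in B=\{u,\dots,v\}\in\cB$. Since $m_k$ and $m_u$ vanish on $\{d>2^k\}$,
\begin{equation}\label{e:split}
m_k(D)g=m_u(D)g+\Pi_kg_B
-\sum_{\xi\in\Lambda}\big(m_v(\xi)-m_k(\xi)\big)\Pi_kg^\xi-\varepsilon_k(D)g .
\end{equation}
Here $g_B=(m_v-m_u)(D)g$ and, for $\theta$ in the cell of $\xi$,
\[
\varepsilon_k(\theta)=1_{\{d\le2^k\}}(\theta)\sum_{k\le j<v}\big(a_j(\theta)-a_j(\xi)\big).
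\]
We estimate the $L^2$ norm of $V^\rho_\cB$ for each term of \eqref{e:split}.

The first term is constant on each block. For the second, Lemma~\ref{l:bourgain} gives
the bound $L^{C(r-2)}(\sum_B\|g_B\|_2^2)^{1/2}$. By H\"older's inequality at each $\theta$,
$\sum_B\|g_B\|_2^2\le J^{1-2/r}\|g\|_2^2$, which is acceptable.

In the third term the coefficient vanishes at the end of each block. By the product rule
and \eqref{e:flat}, the summand with index $\xi$ has $V^\rho_\cB$ at most
\[
2L^{-1/2}\Big(V^\rho(\Pi_kg^\xi:0\le k\le N)+\max_{0\le k\le N}|\Pi_kg^\xi|\Big).
\]
On the cell of $\xi$ we have $d(\theta)=|\theta-\xi|$. So Lemma~\ref{l:bourgain} for the
one-point set $\{\xi\}$ bounds the $L^2$ norm of this expression by
$O(L^{-1/2}\|g^\xi\|_2)$. The sum over $\xi$ is $O(\|g\|_2)$.

Finally, $|\varepsilon_k|\le2\min(1,L2^{-k}d)1_{\{d\le2^k\}}$ by the variation and Lipschitz
hypotheses. Hence $\sum_k|\varepsilon_k|^2\lesssim\log L\lesssim L^{r-2}$, and Plancherel's
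theorem handles the fourth term.
\end{proof}

\section{Variational estimates at a single frequency}\label{s:var}

Fix $f\in L^p(\R)$, and let $w$ and $m$ be as in Theorem~\ref{t:model}. For fixed $x$, the
operator $g\mapsto Q_k(f,g)(x,\cdot)$ is the multiplier with symbol
\begin{equation}\label{e:symbol}
\lambda_k(x,\theta)=w(2^kx)\,2^k\int f(y)h_{I_k(x)}(y)e_\theta(y-x)\,dy .
\end{equation}
Observe that
\begin{equation}\label{e:dom}
|\lambda_k(x,\theta)|\le|(E_{k+1}-E_k)(fe_\theta)(x)| .
\end{equation}
Let $G_k=\{x:E_j|f|^p(x)\le1\text{ for }0\le j\le k\}$. For $x\in G_k$ we have
\begin{equation}\label{e:lip}
|\lambda_k(x,\theta)|\le1,\qquad|\partial_\theta\lambda_k(x,\theta)|\le2\pi2^{-k}.
\end{equation}

For $n\ge0$ let $f_n$ be the restriction of $f$ to the set $\{2^{-n}<|f|\le2^{n/(p-1)}\}$.
With $\bar p=\max(p,p/(p-1))$,
\begin{equation}\label{e:trunc}
|f-f_n|\le2^{-n}(1+|f|^p),\qquad2^{2n}|f_n|^2\le2^{\bar pn}|f|^p .
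\end{equation}
Apply Lemma~\ref{l:select} to $f_n$ with $\delta=2^{-n}$. We get a list $\cP_n$, with
associated functions $U^n_k$, such that
\begin{equation}\label{e:count}
\sum_{(I,\xi)\in\cP_n}|I|\le2^{\bar pn+1}\|f\|_p^p .
\end{equation}
Since $f_0=0$, the list $\cP_0$ is empty. Let $\chi$ be equal to $1$ on $[0,1]$, equal to
$0$ on $[2,\infty]$, and affine on $[1,2]$. For $0\le k<N$ define
\begin{equation}\label{e:cut}
\chi^n_k(x,\theta)=1_{G_k}(x)\,\chi\big(U_k^n(x,\theta)\big).
\end{equation}

\begin{lemma}\label{l:cut}
The cutoffs have the following properties.
\begin{enumerate}
\item[(a)] $\chi^n_k$ is nonincreasing in $k$, and constant in $x$ on intervals of
generation $k$.
\item[(b)] $\chi^n_k$ is Lipschitz in $\theta$ with constant $4\cdot2^{-k}$.
\item[(c)] If $\chi^n_k(x,\theta)\ne0$, then $|E_j(fe_\theta)(x)|\le6\cdot2^{-n}$ for
$j=k$ and $j=k+1$.
\end{enumerate}
\end{lemma}

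\begin{proof}
Part (a) is clear from the definitions. Part (b) holds because
$|\partial_\theta U^n_k|\le2^{-k}(U^n_k)^2$, and only the region $U_k^n\le2$ matters.
In (c), we have $U^n_k(\cdot,\theta)<2$ and $E_{k+1}|f|^p\le2$ throughout $I_k(x)$.
Lemma~\ref{l:select} and \eqref{e:trunc} then give
$|E_{k+1}(fe_\theta)|\le3\cdot2^{-n}+3\cdot2^{-n}$ on this interval. Averaging over it
gives the case $j=k$.
\end{proof}

Now put
\[
a^n_k=(\chi^n_k-\chi^{n+1}_k)\lambda_k .
\]
We have $\chi^0_k=1_{G_k}$, and $|\chi^n_k\lambda_k|\lesssim2^{-n}$ by \eqref{e:dom} and
Lemma~\ref{l:cut}(c). Using also \eqref{e:lip} and Lemma~\ref{l:cut}(b), we find
\begin{equation}\label{e:pieces}
1_{G_k}\lambda_k=\sum_{n\ge0}a^n_k,\qquad|a^n_k|\lesssim2^{-n},\qquad
\Lip(a^n_k(x,\cdot))\lesssim2^{-k}.
\end{equation}

\begin{lemma}\label{l:single}
Let $I$ be a dyadic interval of generation $l$, where $0\le l<N$. Let $\xi\in\R$, $r>2$ and
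\[
W^n_{I,\xi}(x)=1_I(x)\,S^r\big(a^n_k(x,\xi):l\le k<N\big).
\]
Then $\|W^n_{I,\xi}\|_s\lesssim2^{-n}|I|^{1/s}$ for every $1<s<\infty$.
\end{lemma}

\begin{proof}
By \eqref{e:symbol} and Lemma~\ref{l:cut}(a), the function $e_\xi(x)a_k^n(x,\xi)$ is
$w(2^kx)$ times a function that is constant on intervals of generation $k$. It is
therefore constant on intervals of generation $k+m+1$, and has mean zero on those of
generation $k+m$. So for $k\ge l$ these functions are martingale differences on $I$.
By \eqref{e:dom} they are dominated in modulus by
\[
\Delta_k=1_{\Omega_k}(E_{k+1}-E_k)(fe_\xi),\qquad
\Omega_k=\{x:\chi_k^n(x,\xi)+\chi_k^{n+1}(x,\xi)>0\}.
\]
Each $\Omega_k$ is a union of intervals of generation $k$, so the $\Delta_k$ are also
martingale differences. The sets $\Omega_k$ decrease, so $\sum_{l\le k<N}\Delta_k$
telescopes. By Lemma~\ref{l:cut}(c) this sum is bounded by $12\cdot2^{-n}$. Apply the first
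inequality of Theorem~\ref{t:mart} to the first sequence, and the second inequality to
$(\Delta_k)$.
\end{proof}

\section{Proof of Theorem~\ref{t:model}}\label{s:proof}

The operator
\[
Tf(x)=\sup_{\|g\|_2=1}\big\|S^\rho\big(\lambda_k(x,D)g:0\le k<N\big)\big\|_2
\]
is sublinear in $f$. We show that $Tf\lesssim1$ outside a set of measure $O(\|f\|_p^p)$.
By homogeneity, $T$ is then of weak type $(p,p)$ for every $1<p<\infty$, and the
Marcinkiewicz theorem completes the proof. Fix $r\in(2,(2+\rho)/2]$ so close to $2$ that
$C(r-2)(\bar p+2)\le\frac14$, where $C$ is the constant of Proposition~\ref{p:multi}.

\subsection{The exceptional set}
Let $\cT_n$ be the lists $\cP_n$ and $\cP_{n+1}$ joined together, and put
$M_n=2^{(\bar p+1)n}$. Define
\[
\cE_n=\Big\{\sum_{(I,\xi)\in\cT_n}1_I>M_n\Big\}\cup
\bigcup_{(I,\xi)\in\cT_n}\big\{W^n_{I,\xi}>2^{-n/2}\big\},\qquad
\cE=(\R\setminus G_{N-1})\cup\bigcup_{n\ge0}\cE_n .
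\]
Chebyshev's inequality, Lemma~\ref{l:single} with $s=2\bar p+2$, and \eqref{e:count} give
\[
|\cE_n|\lesssim M_n^{-1}\sum_{(I,\xi)\in\cT_n}|I|\lesssim2^{-n}\|f\|_p^p .
\]
Also $|\R\setminus G_{N-1}|\le\|f\|_p^p$, by the weak type bound for the dyadic maximal
function. Hence $|\cE|\lesssim\|f\|_p^p$.

\subsection{The estimate outside the exceptional set}
Fix $x\notin\cE$ and $n\ge0$, and write $a_k=a^n_k(x,\cdot)$. The set
\[
\Lambda_n=\{\xi:(I,\xi)\in\cT_n\text{ for some }I\ni x\}
\]
has at most $M_n$ points. Suppose that $a_k(\theta)\ne0$. Then $\chi_k^n(x,\theta)$ and
$\chi_k^{n+1}(x,\theta)$ are not both $1$, so $U_k^n(x,\theta)$ or $U_k^{n+1}(x,\theta)$
exceeds $1$. Each of these sums has at most $M_n$ terms. Consequently
\begin{equation}\label{e:near}
|\theta-\xi|\le M_n2^k\quad\text{for some $(I,\xi)\in\cT_n$ with $I\supseteq I_k(x)$.}
\end{equation}
In particular $a_k$ vanishes at distance more than $M_n2^k$ from $\Lambda_n$. If
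$\Lambda_n$ is empty then all the $a_k$ vanish, so assume that it is not.

Next we bound the variation at an arbitrary $\theta$. Let $k_0$ be the least $k$ with
$a_k(\theta)\ne0$, if there is one, and take $(I,\xi)$ from \eqref{e:near} with $k=k_0$.
The generation of $I$ is at most $k_0$. So by \eqref{e:pieces} and the choice of $x$,
\begin{align*}
S^r(a_k(\theta))&\le W^n_{I,\xi}(x)+\sum_{k_0\le k<N}|a_k(\theta)-a_k(\xi)|\\
&\lesssim2^{-n/2}+\sum_{j\ge0}\min(2^{-n},M_n2^{-j})\lesssim2^{-n/2}.
\end{align*}

Thus, for a small constant $c>0$ depending only on $p$, the functions
$\theta\mapsto c2^{n/2}a_k(M_n\theta)$ satisfy the hypotheses of
Proposition~\ref{p:multi} with $\Lambda=M_n^{-1}\Lambda_n$ and $L=2^{(\bar p+2)n+1}$.
The conclusion of that proposition is unchanged by a common dilation of the symbols.
By the choice of $r$,
\[
\big\|S^\rho\big(a^n_k(x,D)g\big)\big\|_2
\lesssim2^{-n/2}L^{C(r-2)}\|g\|_2\lesssim2^{-n/4}\|g\|_2 .
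\]
Since $x\in G_k$ for all $k<N$, we may sum over $n$ by \eqref{e:pieces}. This gives
$Tf(x)\lesssim1$, and proves Theorem~\ref{t:model}. \qed

\end{document}
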